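\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand\E{\mathbb E}
\newcommand\TT{\mathbb T}
\newcommand\cJ{\mathcal J}
\newcommand\cS{\mathcal S}
\newcommand\bc{\mathbf c}
\newcommand\tp{\mathsf T}
\newcommand\Sine{\mathrm{Sine}_1}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Op{Op}
\DeclareMathOperator\supp{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Eigenphases of generic smooth Anosov maps]{Random matrix statistics for the eigenphases of generic smooth Anosov maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

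\begin{abstract}
Let $\kappa(q,p)=(p+\Phi'(q),-q)$, with $\Phi''>8$, be a $C^\infty$ Anosov map of the two-torus, and let $U_N$ be its quantization. We prove that for almost every such map, held fixed as $N\to\infty$, the eigenphases of $U_N$ have the statistics of the circular orthogonal ensemble at the scale of their mean spacing. This is the Bohigas--Giannoni--Schmit conjecture for a generic member of the family.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the unitary matrices
\begin{equation}
U=U_N(v)=\mathcal FD,\qquad \mathcal F(q,q')=N^{-1/2}e(-Nqq'),\qquad D=\operatorname{diag}e(N\Phi(q))
\end{equation}
on $\mathcal H=\ell^2(N^{-1}\mathbb Z/\mathbb Z)$. Here $e(x)=e^{2\pi ix}$ and $\Phi(q)=\Lambda q^2/2+v(q)$, where $\Lambda\ge10$ is a fixed even integer and $v$ lies in the open set
\[
\mathcal O=\{v\in C^\infty(\TT;\mathbb R):\Lambda+v''>8\},\qquad \TT=\mathbb R/\mathbb Z .
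\]
The matrix $U$ quantizes, with Planck constant $1/N$, the area preserving Anosov diffeomorphism $\kappa(q,p)=(p+\Phi'(q),-q)$ of $\TT^2$. To look at its eigenphases on the scale of their mean spacing $2\pi/N$, put
\[
\Xi_\phi=\sum_\beta\delta_{N(\beta-\phi)/2\pi},
\]
where the sum runs, with multiplicity, over the real $\beta$ such that $e^{i\beta}$ is an eigenvalue of $U$. Let $\Sine$ be the limit of this point process for Dyson's circular orthogonal ensemble. We deduce the following from Theorem \ref{thm:fixedN}.

\begin{theorem}\label{thm:main}
There is a Gaussian measure $\gamma$ of full support on $C^\infty(\TT;\mathbb R)$ with the following property. For almost every $v\in\mathcal O$, with respect to $\gamma$ or to any translate of $\gamma$, and for every arc $I$, the process $\Xi_\phi$ with $\phi$ uniformly distributed in $I$ converges in law to $\Sine$ as $N\to\infty$.
\end{theorem}

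In particular the conclusion is prevalent in $\mathcal O$. The map is smooth and independent of $N$, the limit is over all integers, and the only average is over the spectrum.

\begin{corollary}\label{cor:gaps}
For these $v$, let $\beta_1\le\dots\le\beta_N\le\beta_{N+1}=\beta_1+2\pi$ be the eigenphases. Then for $s>0$
\[
\lim_{N\to\infty}\frac1N\#\Big\{j:\frac N{2\pi}(\beta_{j+1}-\beta_j)\le s\Big\}=1+E_1'(s),
\]
where $E_1(s)$ is the probability that $\Sine$ has no point in $[0,s]$. The right side is the Gaudin--Mehta spacing distribution.
\end{corollary}

\begin{remark}
Some maps must be excluded. The conclusion fails for the linear map \cite{Ke}, and for even $v$ the matrix $U$ has a parity symmetry. The proof does not exhibit an explicit $v$ for which the conclusion holds.
\end{remark}

Gell-Redman, Hassell and Zelditch \cite{GHZ} showed that the phase shifts of a semiclassical potential equidistribute. Following \cite{Ze}, they treated the scattering matrix as a quantized symplectic map. The finer question behind that work and \cite{DGHH} is how the eigenphases of such a map are spaced. For integrable maps one expects Poisson statistics, and Zelditch and Zworski \cite{ZZ} verified this for the pair correlation in a special family. For chaotic maps Bl\"umel and Smilansky \cite{BS} predicted the statistics of the circular ensembles, which is the unitary form of the conjecture of Bohigas, Giannoni and Schmit \cite{BGS}. The scattering map of a compactly supported potential is the identity outside a compact set, so it is never Anosov, and we prove nothing about it here. The nonlinear cat maps above are the standard test of the prediction \cite{BO}. Section \ref{sec:comp} describes earlier results and the origin of the methods.

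The proof has two parts. Both use perturbations of $v$ with $N^\delta$ parameters, which are small enough for $\gamma$ to absorb them. A first perturbation gives control of $U^t$ up to a small power of $N$ (Section \ref{sec:prop}). It follows that a second, much weaker perturbation acts on a narrow spectral window like a GOE matrix (Section \ref{sec:trace}). We then show that applying the second perturbation reproduces this property on a narrower window. Finitely many repetitions reach the mean spacing (Section \ref{sec:univ}).

\medskip\noindent\textbf{Conventions:} We write $\av B=N^{-1}\Tr B$. An event holds with overwhelming probability (w.o.p.) if it fails with probability $O(N^{-\infty})$. We write $A\prec B$ if, for each $\epsilon>0$, $|A|\le N^\epsilon B$ w.o.p. Estimates are made simultaneous in continuous spectral parameters by a union bound over a polynomially fine net. We use the iterated noncommutative Khintchine inequality \cite{HP}. It says that, for independent standard Gaussians,
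$\|\sum g^{(1)}_{c_1}\cdots g^{(L)}_{c_L}B_{c_1\dots c_L}\|$ is $\prec$ the largest norm of the $2^L$ block matrices in which each $c_i$ serves as either a row or a column index.

\section{Dynamics}

Fix integers $r\ge R\ge10$, on which constants may depend, and put
\[
K_1=N^{\delta_1},\qquad K=\lfloor N^\delta\rfloor,\qquad T=N^{\delta'},\qquad \sigma=K^{-r-2}.
\]
The exponents $\delta_1\gg\delta\gg\delta'>0$ are chosen small in this order, and $\delta_1$ depends on $R$ but not on $r$. Let $\mathcal V$ be the set of real trigonometric polynomials $v_0$ of degree at most $K_1$ with $\|v_0\|_{C^6}\le R$ and $\Lambda+v_0''\ge8$. All estimates are uniform in $v_0\in\mathcal V$.

Choose nonnegative $\psi,\varphi,\chi\in C_c^\infty(\mathbb R)$ as follows:
\begin{itemize}
\item $\supp\psi\subset(-1,1)$ and $\sum_{c\in\mathbb Z}\psi(x-c)^2=1$;
\item $\supp\varphi\subset(-6,6)$, $|\varphi'|\le1$, and $\varphi(x)=x+2$ on $[-1,1]$;
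\item $\chi\le1$, and $\chi=1$ on $[-20,20]$.
\end{itemize}
For a \textbf{cell} $c\in\mathbb Z/K$ let $\psi_c(q)=\psi(Kq-c)$, regarded as a function on $\TT$. Define $\varphi_c,\chi_c$ likewise, and let $\pi_c=\psi_c^2$. Until the end of Section \ref{sec:trace},
\[
v=v_0+\sigma\sum_c\omega_c\varphi_c ,
\]
where the $\omega_c$ are independent with a fixed smooth density supported in $[-1,1]$. The positions along an orbit satisfy $q_{t+1}+q_{t-1}=\Phi'(q_t)$. We use the times
\[
t_0=\Big\lfloor\frac{\log K}{10\log(\Lambda+R+3)}\Big\rfloor,\qquad t_1=\lceil(2r+20)\log K\rceil .
\]

\begin{lemma}\label{lem:classical}
Fix $c$, the $\omega_b$ with $b\ne c$, and an initial point with $q_0\in\supp\pi_c$. Let $t_1/2\le t\le3t_1$ and $f=\sum_{-1\le u\le t}a_uq_u$, where $a_u\in\mathbb Z$, $a_t\ne0$ and $\sum|a_u|\le4$. Then the random variable $f\in\TT$ has a bounded density. So does $q_t-q_0$ for $t\ge1$, when $\omega$ is fixed and the initial point is uniformly distributed.
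\end{lemma}

\begin{proof}
Lift the orbit to $\mathbb R$. Let $h_{t,u}$ be the determinant of the tridiagonal matrix with diagonal $\Phi''(q_j)$, $u<j<t$, and off-diagonal entries $-1$. Then $h_{t,u}\ge7h_{t,u+1}$, $h_{t,u}\ge7h_{t-1,u}$, and
\[
\partial_{\omega_c}q_t=\sigma\sum_{0\le u<t}h_{t,u}\varphi_c'(q_u)\in[\tfrac56,\tfrac76]\,\sigma Kh_{t,0}.
\]
Hence $|\partial_{\omega_c}f|\asymp\sigma Kh_{t,0}\ge K$. Split $[-1,1]$ into intervals on which $f$ changes by an amount between $1/2$ and $1$. On each of them $\Phi''(q_j)$ changes by $O(7^{j-t}+\sigma K^2)$. The derivative of $\log h_{t,0}$ with respect to a diagonal entry is at most one, so $h_{t,0}$ changes by a bounded factor. This proves the first claim. For the second, argue in the same way with $\partial_pq_t=h_{t,0}$.
\end{proof}

\noindent\textbf{Short times:} A \textbf{multiplier} is a function $M(q)$, independent of $\omega$, with $|M^{(k)}|\le C_kK^k$ for $k\ge0$. A \textbf{cutoff at $c$} is a multiplier supported within $O(1/K)$ of $c/K$. A \textbf{word} of length $t$ is a product
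\[
V=M_tUM_{t-1}\cdots UM_0
\]
in which all but boundedly many of the multipliers equal $1$. We say that $M_u$ is inserted at time $u$.

For $t\le\epsilon_R\log N$, Egorov's theorem gives
\begin{equation}\label{eq:egorov}
V=U^t\Big(\Op\Big(\prod_uM_u(q_u)\Big)+O(N^{-1/2})\Big)
\end{equation}
with a symbol of class $S_{1/10}$, and $V=O(N^{-\infty})$ if no orbit meets all the supports. This remains true if multipliers of modulus at most one are inserted at every time. See \cite[Ch.\ 11]{Zw} and \cite{FNW}. The dependence of $v$ on $N$ is harmless: conjugation by $\mathcal F$ is exact, and each derivative of $\Phi$ in the expansion for conjugation by $D$ costs at most $K_1$. We take $\delta$ so small that $3t_1\le\epsilon_R\log N$.

\medskip\noindent\textbf{Mixing:} Identify $\mathcal H\otimes\mathcal H$ with the matrices under the Hilbert--Schmidt norm. Then $U\otimes\bar U$ is $B\mapsto UBU^*$. Let $\Pi B=\av B\,\mathrm{Id}$. A \textbf{link} is a function $\rho(q,q')$ with $k$th derivatives $O(K^k)$, supported in $|q-q'|\le20/K$, and with $\rho(q,q)=1$. It acts by entrywise multiplication. A \textbf{comb} of size $m$ is a set of times $\{u+jt_0+i:0\le j<m,\ i=0,1,2\}$. Sizes of combs are independent of $N$.

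\begin{lemma}\label{lem:mix}
There is $m_0$, independent of $\delta'$, with the following property. Let $\mathcal M$ be the evolution under $U\otimes\bar U$ through a comb of size $m_0$, with a link inserted at each time of the comb. Then $\|\mathcal M-\Pi\|\le N^{-3}$. If $V_\bc$ is the evolution under $U$ through the comb, with $\pi_{c_i}$ inserted at its $i$th time, then
\begin{equation}\label{eq:flat}
\sum_\bc V_\bc YV_\bc^*\le C\av Y\qquad\text{for all }Y\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Write $B(q+j/N,q)=\sum_k\hat B(j,k)e(kq)$ with $|j|,|k|\le N/2$. Conjugation by $\mathcal F$ moves the frequency $(j,k)$ to $(k,-j)$. Conjugation by $D$ multiplies the $j$th diagonal by $e(N\Phi(q+j/N)-N\Phi(q))$. By nonstationary phase we may change each step by $O(N^{-\infty})$ so that every contributing path of frequencies $(j_t,-j_{t-1})$ obeys
\[
j_{t+1}+j_{t-1}=a_tj_t+O(K_1^2)\pmod N,\qquad 7\le a_t\le\Lambda+R+2 .
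\]
The links force $|j_t|\le20N/K$ on the comb. By the choice of $t_0$, $j_t=O(NK^{-9/10})$ throughout, so no reduction modulo $N$ occurs. If $|j_t|>K_1^3$, then $|j|$ grows by a factor at least $3$ per step in one time direction. Hence $|j_t|\le K_1^3$ at distance $\log N$ or more from both ends.

Take a comb of duration at least $3\log N$, and a middle interval of length $t_2=C_R\log K_1$. At each time of this interval we may insert the projection $P$ onto $|j|,|k|\le K_1^3$. Since $(\rho-1)P=O(K_1^4/N)$, the links in the interval can be deleted. The interior copies of $P$ can then be deleted too, because a path which leaves the range of $P$ keeps growing and stays below $K_1^C$.

What remains is $P(U\otimes\bar U)^{t_2}P$. By Egorov's theorem its entries are, up to $O(N^{-1/2})$, the correlations of Fourier modes under $\kappa^{t_2}$. Area preserving Anosov maps of $\TT^2$ mix smooth functions exponentially, uniformly on $C^4$-compact families \cite[\S2]{GL}. If $C_R$ is large and $\delta_1$ is small, the operator is therefore $\Pi+O(1/K_1)$. All factors of $\mathcal M$ fix the identity and preserve the trace, so $\mathcal M=\Pi+O(1/K_1)$. When combs are concatenated the differences $\mathcal M-\Pi$ multiply. This proves the first claim.

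For the second, let $g=(1-\frac12\sum\pi_c^2)^{1/2}$. Then
$Y\mapsto\frac12\sum\pi_cY\pi_c+\sum g\psi_cYg\psi_c$ is a link, and it dominates half of the map $Y\mapsto\sum\pi_cY\pi_c$.
\end{proof}

\section{Semiclassical propagator}\label{sec:prop}

Let $\cS(B)=\sum_c\psi_cB\psi_c$ and $A_k=\sum_ce(kc/K)\psi_c$. Then $\cS(B)$ is the average of $A_kBA_k^*$ over $k\in\mathbb Z/K$. Let $\cJ$ be the projection which keeps the matrix entries with $|q-q'|\le2/K$. Put $s_1=\log^2N$.

\begin{proposition}\label{prop:long}
There are $s_0=O(\log N)$ and $\delta'>0$ such that the following hold w.o.p.\ for all $|s|,|s'|\le T$.
\begin{enumerate}
\item[(a)] $\av{|\cJ U^s|^2}\le T^{-10}$ if $s\ne0$.
\item[(b)] $\|\chi_bU^s\chi_a\|\le T^{-10}$ if $|s|\ge s_0$.
\item[(c)] $\|B^*U^sB\|\le T^{-10}$ if $|s|\ge3s_1$, where $B=\cS(U^t)$ with $0<|t|\le s_0$, or $B=A_kU^t\psi_c$ with $|t|\le s_0$.
\item[(d)] $\|\cJ(U^s\otimes\bar U^{s'})\cJ-\delta_{ss'}\Pi\|\le T^{-10}$ if $|s|,|s'|\ge5s_1$.
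\end{enumerate}
\end{proposition}

The vectors that realize these norms depend on $\omega$. We therefore work on the space $\mathcal K$ of square integrable functions of $\omega$ with values in $\mathcal H$ or $\mathcal H\otimes\mathcal H$. Let $\E_c$ be the average over $\omega_c$, and $n_c=1-\E_c$. These are commuting orthogonal projections. The \textbf{record} of a joint eigenvector is the set of $c$ with $n_c=1$. The vector depends only on the variables in its record.

Let $\mathcal K_d$ be spanned by the vectors whose record has at most $d$ elements. Each entry of $D$ involves boundedly many variables, and all words will have length $O(T)$. Thus our operators and their adjoints map $\mathcal K_d$ into $\mathcal K_{d+O(T)}$. Write $F\approx0$ if, for every fixed $p$, the norm of $F$ on $\mathcal K_{pT}$ is $O(T^CK^{-c})$, with $C,c>0$ independent of $p$ and $\delta'$. For a family, $(F_c)_c\approx0$ refers to the column $\Psi\mapsto(F_c\Psi)_c$.

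If $F$ is a random matrix and $F\approx0$, then evaluating on constant functions gives
$\E\Tr(F^*F)^p\le C_pN^2(T^CK^{-c})^{2p}$. Hence $\|F\|\le T^{-10}$ w.o.p.\ when $\delta'$ is small. It suffices to prove (a)--(d) in the sense of $\approx$. We use four elementary facts.

\begin{enumerate}
\item[(F1)] On $\mathcal K_{pT}$ we have $\sum n_c\le pT$, and so $\|\sum n_c\Psi_c\|^2\le pT\sum\|\Psi_c\|^2$.
\item[(F2)] Put $\hat F_k=\sum_ce(kc/K)F_c$. Then $\sum F_cF_c'$ is the average of $\hat F_k\hat F'_{-k}$, similarly for three factors, and $\sum\|F_c\Psi\|^2$ is the average of $\|\hat F_k\Psi\|^2$. The transform of a family of cutoffs is a multiplier, and $\hat n_k=O(T)$. So a summation index carried by cutoffs inside words, and by factors $n_c$ at their ends, can be traded for multipliers at the cost of a power of $T$. We say that the index is \textbf{absorbed}.
\item[(F3)] If $V$ has a factor supported in $\supp\pi_c$ next to a factor $D$, then $\E_cV\E_c=O(N^{-\infty})$. Indeed $V$ is an exponential sum in $\omega_c$, bounded on $\mathbb R$, all of whose frequencies are at least $N\sigma$.
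\item[(F4)] $U^\tp=DUD^{-1}$. The transpose of a word is thus the reversed word conjugated by $D$. Transposition on $\mathcal K$ preserves the relation $\approx$.
\end{enumerate}

The operators
\[
\nu=\sum_c\pi_cn_c,\qquad \bar\nu=1-\nu=\sum_c\pi_c\E_c
\]
test whether the current cell is in the record. Let $B=\Op(a)+O(N^{-1/3})$ be a nonnegative random operator with $0\le a\in S_{1/10}$. Then
\begin{equation}\label{eq:fresh}
\|\bar\nu B\bar\nu\|\le C\max_c\ \sup_{q_0\in\supp\pi_c}\E_ca+N^{-1/4}.
\end{equation}
To see this, note that $\pi_cB\pi_{c'}=O(N^{-1/3})$ unless $|c-c'|\le1$. Cauchy--Schwarz reduces to $c=c'$, where $B$ may be averaged over $\omega_c$. Finally, $\sum\|\psi_c\E_c\Psi\|^2\le\|\Psi\|^2$.

The next two lemmas say that a state which has left the record does not return to it, and that a localized state does leave it.

\begin{lemma}\label{lem:persist}
If $V$ is a word of length $t\ge t_1$, then $\nu V\bar\nu\approx0$.
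\end{lemma}

\begin{proof}
First let $t\le2t_1$. Let $V^b$ be $V$ with $1-\chi_b$ inserted at all times $u<t$. It does not depend on $\omega_b$. Therefore
\[
\|\nu V\bar\nu\Psi\|^2\le\sum_b\|\psi_bn_bV\bar\nu\Psi\|^2
\le2\sum_b\|\psi_bV^b\bar\nu n_b\Psi\|^2+2\sum_b\|\psi_b(V-V^b)\bar\nu\Psi\|^2 .
\]
Apply \eqref{eq:egorov}, \eqref{eq:fresh} and Lemma \ref{lem:classical}. In the first sum the $b$th symbol is supported where $q_t\in\supp\psi_b$, so this sum is $O(T/K)\|\Psi\|^2$ by (F1). In the second, the total symbol is bounded and is supported where $q_t-q_u=O(1/K)$ for some $u<t$. That event has probability $O(t/K)$.

For a longer word write $V=V_2V_1$ with $V_2$ of length $t_1$. Iterate the identity
$\nu V\bar\nu=(\nu V_2\bar\nu)V_1\bar\nu+\nu V_2(\nu V_1\bar\nu)$.
\end{proof}

\begin{lemma}\label{lem:escape}
Let $V$ be a word of length $s\ge C\log N$, where $C$ depends on the number of multipliers. Then $\nu V\chi_a\approx0$ and $\chi_bV\chi_a\approx0$.
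\end{lemma}

\begin{proof}
Let $V^\nu$ be $V$ with $\nu$ inserted at all times up to $s-t_1$. Expanding $V-V^\nu$ according to the earliest factor $\bar\nu$, Lemma \ref{lem:persist} gives
\begin{equation}\label{eq:old}
\nu V\approx\nu V^\nu .
\end{equation}
Apply $V^\nu$ to a vector with record $S$. By induction, at time $u\le s-t_1$ the result depends only on variables within distance $7u$ of $S$, and after $\nu$ it is localized in those cells. Let $N_c$ be the projection onto records having an element within distance $T^2$ of $c$. Then $\sum N_c=O(T^3)$.

Choose a comb of size $m_0$ in a stretch of $[0,s-t_1]$ free of multipliers, and insert $\sum\pi_{c_i}=1$ at its times. With $N_\bc=\prod N_{c_i}$ we have shown that $V^\nu=\sum V^\nu_\bc N_\bc$. Absorb $\bc$ and apply \eqref{eq:old} to the resulting words. This gives
\[
\nu V\chi_a\approx\nu\sum_\bc V_\bc\chi_aN_\bc .
\]
By \eqref{eq:flat}, $\sum V_\bc\chi_a^2V_\bc^*\le C/K$ for every $\omega$, while $\sum N_\bc\le T^C$. This proves the first claim. For the second, the first allows us to insert $\bar\nu$ at time $s-t_1$. Then use \eqref{eq:fresh} and Lemma \ref{lem:classical}.
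\end{proof}

Let $\mathsf q_n(x,y)$ be the position $q_n$ on the orbit with $\omega=0$, $q_0=x$, $q_1=y$. Let $\Sigma_n$ be the set of triples $\bc$ for which $\mathsf q_n(c_1/K,c_2/K)$ is within $K^{-1/2}$ of $c_3/K$. For $0\le n\le2t_0$ the function $\mathsf q_n$ has Lipschitz constant $O(K^{1/5})$. Hence a word with cutoffs at $c_1,c_2,c_3$ at times $u,u+1,u+n$ is $O(N^{-\infty})$ unless $\bc\in\Sigma_n$. Such relations rarely hold by accident.

\begin{lemma}\label{lem:accident}
Let $V_\bc$ be a word with cutoffs at $c_1,c_2,c_3$ inserted at times $u_1,u_2,u_3$, where $\max u_i\ge s_1$. Then $(V_\bc\chi_a)_{\bc\in\Sigma_n}\approx0$ in each of the following cases.
\begin{enumerate}
\item[(i)] $n=0$ and $u_1\ne u_3$. Here $c_2$ and $u_2$ are omitted.
\item[(ii)] $n=2$, and $u_1,u_2,u_3$ is not a progression with step $\pm1$.
\item[(iii)] $n\le2t_0$, $u_2=u_1\pm1$ and $u_3\ne u_1\pm n$, with the same sign.
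\end{enumerate}
\end{lemma}

\begin{proof}
Let $u=\max u_i$ and discard the part of the word after time $u$. By Lemma \ref{lem:escape} and (F2) we may insert $\bar\nu$ at time $u-t_1$. Fix the $c_i$ with $u_i<u-t_1$, and regard the corresponding positions as constants. By \eqref{eq:fresh}, it suffices to show that an orbit started at time $u-t_1$ satisfies the relation with probability $O(K^{-1/2})$.

In the three cases the relation confines, respectively,
\[
q_{u_3}-q_{u_1},\qquad q_{u_3}+q_{u_1}-q_{u_2+1}-q_{u_2-1},\qquad q_{u_3}-q_{u_1\pm n}
\]
to an interval of length $O(K^{-1/2})$. In (ii) the last two terms are replaced by a constant if $u_2<u-t_1$. In (iii) the last term is replaced by a constant if $u_1<u-t_1+3t_0$, since then $q_{u_1}$ and $q_{u_2}$ vary by less than $1/K$. By the hypotheses, a term of index at least $u-3t_0$ always survives. Lemma \ref{lem:classical} applies.
\end{proof}

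\begin{proof}[Proof of Proposition \ref{prop:long}]
Part (b) is Lemma \ref{lem:escape} for $V=U^s$, and this defines $s_0$. Taking adjoints, we assume $s>0$ in the other parts.

\smallskip\noindent\textbf{Part (a).} The quantity is at most $N^{-1}\sum_b\|\chi_bU^s\psi_b\|_{HS}^2$. For $s\le2t_1$ this is $O(1/K)$ by \eqref{eq:egorov} and Lemma \ref{lem:classical}. For larger $s$, apply the column $(\chi_bU^s\psi_b)_b$ to $\Psi=N^{-1/2}f(\omega)\mathrm{Id}\in\mathcal K_{pT}$. We have $\langle\Psi,\nu\Psi\rangle=O(T/K)\|f\|^2$. By Lemma \ref{lem:persist} we may therefore insert $\bar\nu$ at time $s-t_1$, and \eqref{eq:fresh} finishes the proof.

\smallskip\noindent\textbf{Part (c).} Let $B$ be any average of operators $M'U^tM$ with $|t|\le s_0$, such that $\av{BB^*}\approx0$. By (a) this includes the operators in (c). We first show that
\begin{equation}\label{eq:onesided}
F:=\nu U^sB\approx0\qquad(s\ge s_1).
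\end{equation}
Take a comb of large size $m$ in $[0,s-s_0]$ and treat its times in increasing order. At each one insert $\sum\pi_c=1$, and split the $c$th term as
\[
F_c=F_cn_c+\E_cF_c\E_c+n_cF_c\E_c .
\]
After the earlier indices are absorbed, the last terms have a sum of the form $\sum_cn_c(\nu U^{s'}\chi_c)\pi_cVB(1-n_c)$ with $s'\ge s_0$. This is $\approx0$ by Lemma \ref{lem:escape} and (F1). Hence $F\approx\sum_IF^I$, where the indices in $I$ have $\E_{c_i}$ on both sides and the others have $n_{c_i}$ on the right. Let $m_1$ be a large constant and $m=(m_1+1)(m_0+1)$.

If $|I|\le m_1$, some subcomb of size $m_0$ avoids $I$. Absorb all indices outside it. By \eqref{eq:flat} and (F1), what remains is bounded by a power of $T$ times the norm of $\av{BB^*}^{1/2}$ on $\mathcal K_{O(T)}$. Thus $F^I\approx0$.

If $|I|>m_1$, expand $M'U^tM=\sum B_{\mathbf b}$ by inserting $\sum\pi_{b}=1$ at every time. Up to $O(N^{-\infty})$, two consecutive cells determine the next one up to boundedly many choices. So we need only keep $K^2C^{s_0}\le N^{C_1}$ itineraries $\mathbf b$, with $C_1$ independent of $m_1$. Each $B_{\mathbf b}$ depends on $O(\log N)$ variables. By (F3), all $c_i$ with $i\in I$ must be among them.

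Fix $\mathbf b$ and these $c_i$. Let $V_\bc$ be the evolution through the comb, and sum $V_\bc V_\bc^*$ over the other indices. A fixed cutoff followed by a subcomb of size $m_0$ reduces the norm by a factor $C/K$. This follows from \eqref{eq:flat}, which also bounds its partial sums. The reduction occurs at least $m_1/(3m_0+6)-1$ times. For large $m_1$ this outweighs $N^{C_1}$, and \eqref{eq:onesided} follows.

Now let $\Psi'=U^sB\Psi$. By (F3),
\[
\|\bar\nu D\Psi'\|^2\le\sum_c\|\psi_c\E_cD\Psi'\|^2\le2\langle\Psi',\nu\Psi'\rangle+O(N^{-\infty})\|\Psi\|^2 .
\]
So $\bar\nu DU^sB\approx0$. By (F4), the transpose of $B^*U^{s'}\mathcal F\nu$ is $\nu U^{s'+1}B'D^{-1}$, where $B'=D^{-1}\bar BD$ is of the same type as $B$. This is $\approx0$ for $s'\ge s_1$. Inserting $\nu+\bar\nu$ between $\mathcal F$ and $D$ gives $B^*U^{s+s'+1}B\approx0$.

\smallskip\noindent\textbf{Part (d).} Let $F_c=\cJ(V_c\otimes V_c')\cJ$. Here $V_c$ is a word of length $s$ which depends on $c$ through one or two factors supported in $\supp\varphi_c$, one of them at a time in $[s_1,s-s_1]$. The operator $V'_c$ is a word in $\bar U$ or $\bar U^{-1}$. We claim that
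\begin{equation}\label{eq:average}
\sum_cF_c\approx\sum_c\E_cF_c\E_c .
\end{equation}
Lemma \ref{lem:escape} gives $\cJ(V\chi_c\otimes1)\approx0$ for words of length at least $s_1$. Splitting $V_c$ at its earliest $c$-dependent factor shows that $(F_c)_c\approx0$. Splitting at the latest one shows that $(F_c^*)_c\approx0$. Now \eqref{eq:average} follows from (F1).

If $s'<0$, insert $\sum\pi_c=1$ in the middle of $U^s$. The frequencies of $\bar U^{s'}=(U^\tp)^{|s'|}$ in $\omega_c$ are nonnegative. The right side of \eqref{eq:average} is then $O(N^{-\infty})$, as in (F3).

Let $s'>0$. Put $\tilde\pi_c=\pi_c/\sum_b\pi_b\varphi_b$, so that $\rho(q,q')=\sum\tilde\pi_c(q)\varphi_c(q')$ is a link. Insert $\tilde\pi_c$ at a time $u\in[s_1,s-s_1]$ of the first factor, and apply $(2\pi iN\sigma)^{-1}\partial_{\omega_c}$. The result has $\omega_c$-average $O(1/N\sigma)$. It is also the sum of the insertions of $\varphi_c$ at all times of the first factor, minus those in the second. Sum over $c$ and use \eqref{eq:average}. The insertion at $u$ itself returns the original operator. Thus, up to $\approx0$, the original operator is a signed sum of $O(T)$ terms in which $\rho$ joins the time $u$ to another time of either factor.

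Repeat this at each time of a comb of size $m_0$ in $[s_1,s-s_1]$, absorbing the earlier links each time. A term with a link inside the first factor is $\approx0$ by Lemma \ref{lem:accident}(i). In the other terms each comb time $u$ is joined to a time $u'$ of the second factor.

Single out the links at three comb times $u,u+1,u+n$ with $n\le2t_0$, and absorb the rest. The term takes the form $\sum_{\bc\in\Sigma_n}\cJ(V_\bc\otimes\bar V_\bc')\cJ$ with $\sum V_\bc V_\bc^*\le C$. Its norm is bounded by the largest norm of the columns $(V_\bc'\chi_a)_{\bc\in\Sigma_n}$. By (F4) it is also bounded by that of the reversed columns. In at least one direction the latest of the three times is at least $s_1$. By Lemma \ref{lem:accident}(ii), the term is $\approx0$ unless each triple of the comb is joined to three consecutive times, in direct or reverse order. By (iii), it is $\approx0$ unless $u'=d+u$ throughout the comb or $u'=d-u$ throughout the comb.

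In the first case Lemma \ref{lem:mix} replaces the linked part by $\Pi$. We obtain a rank one operator of norm $\av{|\cJ U^{d}|^2}^{1/2}\av{|\cJ U^{s-s'+d}|^2}^{1/2}$. By (a) it is $\approx0$ unless $d=0$ and $s=s'$, and then it equals $\Pi$. In the second case, by (F4), the linked part is unitarily equivalent to the partial transpose of $\Pi+O(N^{-3})$. Its norm is $O(1/N)$.
\end{proof}

\section{Trace estimates}\label{sec:trace}

Let $H$ be real symmetric with $\|H\|\le N^3$. Put $G(w)=(H-w)^{-1}$ and $m(w)=\av{G(w)}$. The second perturbation is $X=\sum g_c\psi_c$, with independent standard Gaussians $g_c$. We compare it with an independent GOE matrix $\Gamma$, for which
\begin{equation}\label{eq:wick}
\E\,\Gamma B\Gamma=\av B+N^{-1}B^\tp,\qquad \E\av{A\Gamma}\av{B\Gamma}=N^{-2}\av{AB+AB^\tp}.
\end{equation}
Fix $z=E+i\eta$ with $|E|\le1$ and $1/N\le\eta\le1$. For $w=E\pm iy$ with $y\ge\eta$, define the \textbf{propagators}
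\[
P_j(w)=y^jG(w)^{j+1}\ \ (j\ge0),\qquad Q_j(w)=\frac\eta yP_j(w)\ \ (j\ge1),\qquad Q_0=\Im G(z).
\]
A \textbf{combination} is an integral against a measure, independent of $H$, of total variation $\prec1$. Each $Q$ is a combination of $P$'s.

\begin{lemma}\label{lem:glue}
The product $\eta P_j(w)P_{j'}(w')$ is a combination of $Q$'s.
\end{lemma}

\begin{proof}
Let $y\le y'$. If $w,w'$ lie in the same half-plane and $y'\le2y$, then $G(w)^{j+1}G(w')^{j'+1}$ is an average of $G^{j+j'+2}$ over the segment between them. Otherwise $|w-w'|\asymp y'$, and we use partial fractions. The higher poles give bounded multiples of $Q$'s. The simple poles give $O(\eta/y')(G(w)-G(w'))$. For this term use $G(z)-G(\bar z)=2iQ_0$ and
\begin{equation}\label{eq:ray}
\eta\big(G(E+iy)-G(z)\big)=i\int_\eta^yQ_1(E+is)\,ds .\qedhere
\end{equation}
\end{proof}

The perturbation $X$ translates the spectrum near $E$ by an amount which may be much larger than $\eta$. We remove this translation by setting
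\[
\xi(B)=\av{Q_0B}/\av{Q_0},\qquad B^\circ=B-\xi(B),\qquad Z=X^\circ+i\Gamma^\circ .
\]
The bilinear covariance of $Z$ is the covariance of $X^\circ$ minus that of $\Gamma^\circ$. Let $Z_1,Z_2,\dots$ be independent copies of $Z$. The \textbf{loops} with $k\ge2$ legs, with one leg, and with no legs are respectively
\[
\eta^{k/2-1}\av{P^{(1)}Z_{i_1}\cdots P^{(k)}Z_{i_k}},\qquad
\eta^{-1/2}\av{Q_jZ_i}\ \ (j\ge0),\qquad
\av{Q_j}\ \ (j\ge1).
\]
Here the $P^{(i)}$ are any of the $P_j(w)$. We also count $m(z)-i$ and its conjugate among the loops with no legs, which we call empty. A \textbf{diagram of order $n$} is the expectation of a product of nonempty loops in which each of $Z_1,\dots,Z_n$ occurs exactly twice.

Given $\lambda$ and $\theta$, both negative powers of $N$, we call $H$ \textbf{good at $z$} if
\begin{equation}\label{eq:good}
\text{every diagram of order $n$ is }\prec\lambda^n,\qquad
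\Delta:=\sup_{y\ge\eta}\frac\eta y|m(E+iy)-i|\prec\theta,\qquad \av{|G(z)|}\prec1 .
\end{equation}
The shape of each diagram is fixed as $N\to\infty$, and the bound is uniform in its spectral parameters.

By \eqref{eq:ray}, $\frac\eta y(m(E+iy)-i)$ is a combination of empty loops. Conversely, if $\Delta\le1$, every empty loop is $O(\Delta^{1-\epsilon})$. This follows by interpolating derivatives on $[y,2y]$, since $|m^{(j)}(w)|\le j!\,y^{-j}|\Im m(w)|$.

Define weights by
\[
W_y^2=\int_y^{N^5}\Im G(E+is)\frac{ds}s\asymp|G(E+iy)|\qquad(\eta\le y\le1).
\]
Put $W=W_\eta$, $\tilde Z=\sqrt\eta\,WZW$ and $\tilde P=W^{-1}PW^{-1}$. Then $\|\tilde P\|\le C$, and a nonempty loop equals $(N\eta)^{-1}\Tr(\tilde P\tilde Z\cdots\tilde P\tilde Z)$. For a Gaussian matrix $Y$ with independent copies $Y_i$, write
\[
\Omega(Y;B_0,\dots,B_L)=\E\,\big\|\E_Y[YB_0Y_1B_1\cdots Y_LB_LY]\big\| .
\]

\begin{lemma}\label{lem:norms}
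If $H$ is good at $z$, then $\|\E\tilde Z\otimes\tilde Z\|\prec\lambda$ and $\Omega(\tilde Z;\tilde P^{(0)},\dots,\tilde P^{(L)})\prec\lambda$. Moreover
\[
\|W_yX^\circ W_y\|+\|W_y\Gamma^\circ W_y\|\prec y^{-1/2}\qquad(\eta\le y\le\min(1,\eta/\lambda)).
\]
\end{lemma}

\begin{proof}
The operator $\E\tilde Z\otimes\tilde Z$ is real symmetric. The trace of its $2p$th power is $(N\eta)^2$ times a combination of diagrams of order $2p$. Taking $p$ large gives the first bound.

Let $B$ be the matrix whose norm defines $\Omega$, and expand $\E\Tr(BB^*)^p$ by Wick's formula. The outer legs give $2p$ pairs. A contraction of $Z_i$ with $\bar Z_i$ is a further pair plus twice a contraction of $\Gamma^\circ=\Gamma-\xi(\Gamma)$. By Lemma \ref{lem:glue}, replacing a leg by $\xi(\Gamma)$ moves it to a new loop with one leg and divides by $\av{Q_0}=1+o(1)$. Contracting two legs $\Gamma$ by \eqref{eq:wick} either splits a loop in two, or reverses part of a loop with a factor $(N\eta)^{-1}$, or merges two loops with a factor $(N\eta)^{-2}$. The powers of $\eta$ are exactly those needed to apply Lemma \ref{lem:glue} at the junctions. Traces without legs are $\prec1$. We obtain diagrams of order at least $2p$, so $\E\Tr(BB^*)^p\prec N\lambda^{2p}$.

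Finally $\xi(\Gamma)\prec N^{-1}\eta^{-1/2}$, so \eqref{eq:wick} gives $\|\E(W_y\Gamma^\circ W_y)^2\|\prec1/y$. The same expression for $X^\circ$ differs by $\prec\lambda/\eta$, by the case $L=0$. Apply the Khintchine inequality.
\end{proof}

Proposition \ref{prop:gain} in the appendix is a converse to this lemma, with a loss in the exponent. We use it to get started.

\begin{proposition}\label{prop:start}
Let $\omega$ satisfy Proposition \ref{prop:long}. Let $\mathsf U=e^{-i\phi}D^{1/2}\mathcal FD^{1/2}$ have no eigenvalue within $N^{-2}$ of $-1$, and put $H=i(1-\mathsf U)(1+\mathsf U)^{-1}$ and $\eta_0=T^{-1/100}$. There is $c_1>0$ such that $H$ is good at $E+i\eta_0$ for all $|E|\le\eta_0^{1/3}$, with $\lambda=N^{-c_1}$ and any $\theta\ge\eta_0^{1/3}$. Also $\Im m(E+iy)\asymp1$ for $|E|\le1$ and $\eta_0\le y\le10$.
\end{proposition}

\begin{proof}
Write $\eta=\eta_0$. The matrix $\mathsf U$ is symmetric, so $H$ is real. Proposition \ref{prop:long} is invariant under conjugation by diagonal unitaries, and so applies to $\mathsf U$. For $\Im w>0$,
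\[
G(w)=-\frac1{i+w}-\frac{2i}{(i+w)^2}\sum_{t\ge1}\Big(\frac{i-w}{i+w}\Big)^{t-1}\mathsf U^{-t}.
\]
With Cauchy's formula, this shows that $W^2$ and every propagator have the form
\begin{equation}\label{eq:series}
\sum_{|t|\le T}a_t\mathsf U^t+O(T^{-1}\log N),\qquad a_t=O(\log N).
\end{equation}
By (a), $m(w)=-(i+w)^{-1}+O(1/T)$. This gives all the claims except the bound on diagrams. It also follows from (a) that $\av{|\cS(P)-\av P|^2}\prec T^{-2}$.

By (b), (c) and \eqref{eq:series},
\begin{equation}\label{eq:kato}
\|WB\|\prec1\qquad\text{for $B=\chi_a$ and for the operators $B$ of (c).}
\end{equation}
Since $\av{|\sum x_c\psi_c|^2}\le C|x|^2/K$, we have $\av{BX},\av{B\Gamma}\prec K^{-1/2}\|B\|$ for deterministic $B$. Call a quantity negligible if it is $\prec\eta^{-C}K^{-1/2}$ with an absolute constant $C$. For small $\delta'$ such a quantity is less than $1/T$. In particular the centering of $Z$ has a negligible effect on the norms below.

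\smallskip\noindent\textbf{The covariance.} We have $\E X\otimes X=\cS$ and $\E\Gamma\otimes\Gamma=\Pi+O(1/N)$. Also $0\le\cS-\Pi\le\cJ_0$, where $\cJ_0=\cJ-\Pi$ is a projection. Expand $\cJ_0(W^2\otimes W^2)\cJ_0$ by \eqref{eq:series}. The terms with both times at least $5s_1$ in modulus are controlled by (d). The others contribute $\prec\max_a\|W^2\chi_a\|\prec\eta^{-1/2}$. Thus $\|\E\tilde Z\otimes\tilde Z\|\prec\eta^{1/2}$.

\smallskip\noindent\textbf{The bound $\Omega\prec\eta^{1/2}$.} For $L=0$ we need $\|W(\cS(P)-\av P)W\|\prec\eta^{-1/2}$. This follows from \eqref{eq:kato} for $0<|t|\le s_0$ and from (b) for longer times. Consequently the matrices $\tilde\psi_c=\sqrt\eta\,W\psi_cW$ satisfy $\|\sum\tilde\psi_c^2\|\prec1$, and $\|\tilde Z\|\prec1$.

Let $L\ge1$ and split each leg into $X$ and $\Gamma$. If the outer pair is $\Gamma$, then \eqref{eq:wick} produces a normalized trace containing $Z_1$ once, or a factor $1/N$. Both terms are negligible.

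If the outer pair is $X$ and an inner leg is $\Gamma$, condition on the other legs. We obtain $F=\sum_c\tilde\psi_cB\tilde\Gamma B'\tilde\psi_c$ with $\tilde\Gamma=\sqrt\eta\,W\Gamma W$ and $\|B\|,\|B'\|\prec1$. The main term of $\E FF^*$ is
\[
\eta\sum_{b,c}\av{WB'\tilde\psi_b\tilde\psi_cB'^*W}\,\tilde\psi_bBW^2B^*\tilde\psi_c .
\]
The matrix of coefficients has norm $\prec\eta^{-C}/K$. The same holds for $\E F^*F$, so $F$ is negligible by the Khintchine inequality.

If all legs are $X$, use the iterated Khintchine inequality. Each block matrix is a product of propagators, rows $(\tilde\psi_c)_c$ and columns $(\tilde\psi_c)_c$. The outer pair supplies a row on the far left and a column on the far right. So somewhere a row is followed by a column with a different index. The corresponding factor is $\eta WB_PW$, where $B_P$ is the block matrix with $(b,c)$ entry $\psi_cP\psi_b$. Now
\[
\|B_{\mathsf U^t}(Wf_c)_c\|^2\le2\sum_{b,c}\|\psi_c\mathsf U^t\psi_bWf_c\|^2=\frac2K\sum_{k,c}\|\psi_c\mathsf U^tA_kWf_c\|^2 .
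\]
Use \eqref{eq:kato} on the last expression for $|t|\le s_0$, and (b) on the middle one otherwise. This gives $\|B_PW\|\prec1$, so the factor is $\prec\eta^{1/2}$. All other factors are $\prec1$.

\smallskip\noindent\textbf{The diagrams.} It suffices to treat a connected diagram of order $n$ with $l$ loops. By Proposition \ref{prop:gain} it is $\prec\eta^{-l}N^{-c_0n}$. We claim that it is also $\prec\eta^{l/2}$. A geometric mean of the two bounds then gives $c_1=c_0/3$.

If $l\ge2$, each loop contains some $Z_i$ exactly once, and is therefore a negligible random variable. Let $l=1$. If the two legs of some pair are adjacent, average over that pair and use $\av{|\cS(P)-\av P|^2}\prec T^{-2}$. Otherwise both arcs between the legs of $Z_1$ contain a leg. We have $\|\tilde Z\|_{HS}^2\prec N\eta$, because $\av{W^2\cS(W^2)}\prec1$. Both arcs thus have squared Hilbert--Schmidt norm $\prec N\eta$, and the diagram is $\prec\|\E\tilde Z\otimes\tilde Z\|$.
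\end{proof}

\section{Universality}\label{sec:univ}

The following result for a single value of $N$ implies Theorem \ref{thm:main}.

\begin{theorem}\label{thm:fixedN}
There is a deterministic $t_N\le2\eta_0$ with the following property. Let
\[
\mathsf w=\sigma\sum_c\omega_c\varphi_c+\frac1{\pi N}\arctan(\sqrt{t_N}\,X).
\]
Fix an arc $I$, a function $0\le f\in C_c^\infty(\mathbb R)$, and $\epsilon>0$. Then, uniformly in $v_0\in\mathcal V$, the matrix $U_N(v_0+\mathsf w)$ satisfies w.o.p.
\begin{equation}\label{eq:laplace}
\Big|\frac1{|I|}\int_Ie^{-\Xi_\phi(f)}d\phi-\E e^{-\Sine(f)}\Big|\le\epsilon .
\end{equation}
\end{theorem}

Keep $\lambda=N^{-c_1}$. Fix $\tau>0$ with $N^{C\tau}\le\min(1/\lambda,1/\eta_0)$ for a large absolute constant $C$. Let $\theta=N^{-\alpha}$, where $\alpha>0$ is small in terms of $\tau$. Put $\ell=N^{8\tau-1}$ and
\[
\Theta(H,E)=\frac1\ell\int_0^\ell\exp\Big(-\Tr f\big(\tfrac N\pi(H-E-x)\big)\Big)dx .
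\]
The theorem rests on two lemmas. The point of the first is that $\lambda$ does not deteriorate.

\begin{lemma}\label{lem:descent}
Let $H$ be good at $z=E+i\eta$, where $N^{\tau-1}\le\eta\le\eta_0$. Then $H+\sqrt{(1-\theta)\eta}\,X^\circ$ is good at $E+i\theta\eta$ w.o.p.
\end{lemma}

\begin{lemma}\label{lem:last}
Let $H$ be good at $E+i\eta$, where $N^{\tau-1}\le\eta\le N^{2\tau-1}$, and let $t_*=N^{4\tau-1}$. Then w.o.p.
\[
\Theta(H+\sqrt{t_*}\,X^\circ,E)=\E\,\Theta(H+\sqrt{t_*}\,\Gamma,E)+O(N^{-\tau}).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:descent}]
For $0\le u\le t\le(1-\theta)\eta$ put
\[
\eta_t=\eta-t,\qquad z_t=E+i\eta_t,\qquad Y=\sqrt{t-u}\,X^\circ+\sqrt u\,\Gamma^\circ,\qquad H'=H+Y .
\]
In this proof primed objects refer to $H'$ and $z_t$. The legs $Z_i$ are independent of $Y$ and keep the centering of $(H,z)$.

A \textbf{monomial} is $\lambda^{-n}$ times the $Z$-expectation of a product of loops of $(H',z_t)$ with $n$ pairs of legs, with two changes of normalization. Empty loops are allowed, and each is divided by $\theta$. Each loop $\eta_t^{-1/2}\av{Q_0'Z_i}$, which we call special, is multiplied by $(\eta_t/\theta\eta)^{1/2}\in[1,\theta^{-1/2}]$. Products and conjugates of monomials are monomials. So if $\E F\prec1$ for all monomials $F$, then $F\prec1$ for all of them. We shall prove this for all $t,u$.

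\smallskip\noindent\textbf{Step 1: a priori bounds.} Let $y_*=\eta/\theta$, $w_*=E+iy_*$ and $W_*=W_{y_*}$. Put $\hat Z=\sqrt\eta\,W_*ZW_*$ and $\hat P=W_*^{-1}P'W_*^{-1}$. By Lemma \ref{lem:norms}, $\|\hat Z\|\prec1$ and $\|\E\hat Z\otimes\hat Z\|\prec\lambda$, and w.o.p.\ $Y$ lies in the convex set
\[
\mathcal C=\{Y:\|W_*YW_*\|\le\theta^{1/3}\}.
\]
On $\mathcal C$, a Neumann series gives $\|\hat G(w)\|\le C$ for $y\ge y_*$. The identity
\begin{equation}\label{eq:resolvent}
G'(w)=G'(w_*)+(w-w_*)G'(w_*)^2+(w-w_*)^2G'(w_*)G'(w)G'(w_*)
\end{equation}
gives $\|\hat G(w)\|\le Cy_*/y$ for smaller $y$. Since $y\|G'W_*^{-1}\|^2\le\|\hat G\|$, all propagators satisfy $\|\hat P\|\le C\theta^{-2}$. Integrating over $y\ge y_*$ gives $W_{y_*}'^2\le C(\log N)W_*^2$. We may then exchange $H$ and $H'$ to obtain the reverse inequality.

\smallskip\noindent\textbf{Step 2: the case $u=t$.} First replace $Y$ by a GOE Brownian motion $\Gamma_t$. Let each spectral parameter move toward the real axis with unit speed. By It\^o's formula, in the upper half-plane,
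\begin{equation}\label{eq:ito}
dG'=-G'\,d\Gamma_t\,G'+\big((\av{G'}-i)G'^2+N^{-1}G'^3\big)dt .
\end{equation}
Stop the process if $\Delta'$ reaches $\theta^{0.9}$. Until then $\eta_t|\av{G'^2}|\le\theta^{0.8}$. Take the trace of \eqref{eq:ito}, integrate, and multiply by the final value of $\eta_t/y_t$, a nonincreasing function of $t$. The first drift term contributes $O(\theta^{1.7}\log N)$. The second drift term and the martingale contribute $\prec(N\eta_t)^{-1}\le\theta^3$. So w.o.p.\ the process is never stopped, and all empty loops are $\prec\theta$.

Now differentiate $\E F$ for a monomial $F$. Its normalizing factor is a constant times a product of nonnegative powers of $\eta_t$ and of the heights $y_t$. It is therefore nonincreasing. By \eqref{eq:wick}, \eqref{eq:ito} and Lemma \ref{lem:glue}, the remaining part of $\eta_t\frac d{dt}\E F$ is a combination of expectations of monomials of the same order $n$. These arise in three ways.
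\begin{enumerate}
\item[(A)] A contraction between two different propagators of one loop splits it into two nonempty loops. The coefficient is $\prec1$.
\item[(B)] A new empty loop appears. It comes either from the term $(\av{G'}-i)G'^2$, which replaces $P_j$ by a multiple of $\frac{\eta_t}y(\av{G'}-i)P_{j+1}$, or from a contraction inside one propagator, which replaces $P_j$ by $\av{Q_k}P_{j+1-k}$ with $1\le k\le j$. The new loop gives a factor $\theta$. If a special loop is changed we lose at most $\theta^{-1/2}$.
\item[(C)] The transposed term of \eqref{eq:wick} acts within one loop, or two loops are merged. This gives at least one factor $(N\eta_t)^{-1}\le\theta^3$. We lose at most $\theta^{-2}$ from the normalization of the loops involved.
\end{enumerate}
Thus (B) and (C) each gain $\theta^{1/2}$. Operation (A) can occur at most $2n$ times in a row.

Integrate, and iterate until $M$ gaining operations have occurred. Each integration costs $\int dt/\eta_t\le\log N$. At $t=0$ the special loops vanish identically, by the centering, and all other monomials are $\prec1$ by \eqref{eq:good}. In the remainder the normalized empty loops are $\prec1$, and the rest of the monomial is $\prec N^{Cn}$ with $C$ independent of $M$. Taking $M$ large gives $\E F\prec1$.

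Passing from $\sqrt t\,\Gamma$ to $\sqrt t\,\Gamma^\circ$ shifts the spectral parameters by a real number $s\prec1/N\le\theta^3\eta_t$. Expand $P_j(w+s)=\sum_k\binom{j+k}k(s/y)^kP_{j+k}(w)$ to high finite order. This shows that $F\prec1$ when $u=t$.

\smallskip\noindent\textbf{Step 3: comparison.} Let $L_0,c_0$ be the constants of Proposition \ref{prop:gain} for the exponent $\tau/4$. Consider the random variables
\[
\Omega^Y=\Omega(\hat Z;\hat G(w_0),\dots,\hat G(w_L)),\qquad L\le L_0,
\]
where the $w_i$ have real part $E$ and height at least $\eta_t$. Let $\mu(t)$ be the supremum of $\E\min(\Omega^Y,1)$ over $L$, the $w_i$, and $u\le t$. Assume for now that
\begin{equation}\label{eq:boot}
\mu(t)\le\tfrac12N^{-\tau/4}.
\end{equation}

On $\mathcal C$ the function $\Omega^Y$ is $\theta^{-C}$-Lipschitz for the norm $\|W_*YW_*\|$, where $C$ depends on $L_0$. For real unit vectors $a,b$,
\[
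\E\langle a,W_*YW_*b\rangle^2\le\|\E\hat Z\otimes\hat Z\|+\eta\,\E\langle a,W_*\Gamma^\circ W_*b\rangle^2\prec\lambda+(N\eta)^{-1}.
\]
So $\Omega^Y$ has Lipschitz constant $\prec\theta^{-C}N^{-\tau/2}$ in the underlying standard Gaussian variables. Gaussian concentration, applied to a Lipschitz extension from $\mathcal C$, now gives $\Omega^Y\le N^{-\tau/4}$ w.o.p.

Let $\mathcal L=\E_Z\partial_Z^2$, where $\partial_Z$ differentiates with respect to $H'$ in the direction of a new copy of $Z$. Gaussian integration by parts gives
\[
\partial_u^k\,\E F=(-\tfrac12)^k\,\E\mathcal L^kF .
\]
Apply Taylor's formula of order $M$ at $u=t$. We have $\partial_ZP_j=-\sum_{a+b=j}P_aZP_b$, so $\sqrt{\eta_t}\,\partial_Z$ adds one leg to a loop. Hence $t\mathcal L$ maps a monomial to a combination of monomials times at most $\lambda\theta^{-3}\le1$. By Step 2, every term of the Taylor polynomial is $\prec1$.

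In the remainder, $t^M\mathcal L^MF$ is a sum of products of traces with $n+M$ pairs of legs $\hat Z$. The number of traces, the number of propagators other than single resolvents, and the exponent of the normalizing factor are all bounded in terms of $F$ alone. Proposition \ref{prop:gain} gives
\[
t^M\mathcal L^MF\prec N^{C_F}\big(\theta^{-4}N^{-c_0}\big)^M .
\]
This is $\prec1$ if $\alpha<c_0/8$ and $M$ is large. Thus \eqref{eq:boot} implies that $F\prec1$ for all monomials and all $u\le t$.

\smallskip\noindent\textbf{Step 4: closing the argument.} Under \eqref{eq:boot}, $H'$ is good at $z_t$ w.o.p. Indeed, the empty loops give $\Delta'\prec\theta$. Hence $\Im m'(E+iy)\prec N^\epsilon$ for $y\le N^\epsilon\eta$. Step 1 with $y_*=N^\epsilon\eta$ gives $\av{W'^2_{N^\epsilon\eta}}\prec1$. Together these show that $\av{|G'(z_t)|}\prec1$. The correctly centered legs are $Z'=Z-\xi'(Z)$. Replacing a leg by $\xi'(Z)$ moves it to a special loop, so diagrams in $Z'$ of order $n$ are $\prec\lambda^n$.

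Apply Lemma \ref{lem:norms} to $H'$. By Step 1, the analogue of $\Omega^Y$ with legs $Z'$ and arbitrary propagators is $\prec\theta^{-C}\lambda$. To return to $Z=Z'+\xi'(Z)$, write
\[
\xi'(Z)=\sqrt\eta\,\Tr(B\hat Z),\qquad B=\frac{\hat Q_0}{N\eta\av{Q_0'}},\qquad \|B\|_1\le C\theta^{-4}\av{W_*^2}\prec\theta^{-4}.
\]
An inner leg replaced by this scalar only joins two propagators, as in Lemma \ref{lem:glue}. If an outer leg is replaced, use $\|\E\Tr(B\hat Z)\hat Z\|\le\|B\|_1\|\E\hat Z\otimes\hat Z\|$. Hence $\Omega^Y\prec\theta^{-C}\lambda$.

For small $\alpha$ and large $N$, \eqref{eq:boot} therefore implies $\mu(t)\le N^{-\tau/2}$, uniformly in $t$. The function $\mu$ is continuous, and $\mu(0)\prec\lambda$. So \eqref{eq:boot} holds for all $t$. Take $t=(1-\theta)\eta$ and $u=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:last}]
Use the notation of the last proof, now with $t=t_*$ and $y_*=\ell$. Lemma \ref{lem:norms} gives $\|W_*YW_*\|\prec N^{-2\tau}$. From \eqref{eq:wick} and the diagrams of order one we get $\|W_*YW_*\|_{HS}^2\prec N^{4\tau}$.

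Let $|w-E|\le3\ell$. By the resolvent identity and \eqref{eq:resolvent}, the quantities
\[
N^{-1}\|W_*^{-1}G'(w)^2W_*^{-1}\|_1\qquad\text{and}\qquad\|W_*^{-1}(G'(w)-G(w_*))W_*^{-1}\|_{HS}
\]
are at most $N^{C\tau}(1+1/N|\Im w|)^2$, with $C$ absolute. The first bound holds on all of $\mathcal C$.

By the Helffer--Sj\"ostrand formula, $\mathcal L\Theta$ is an integral of the expressions
\[
N^{-2}\,\E_Z\Tr(G'^2Z)\Tr(G'^2Z)\qquad\text{and}\qquad N^{-1}\E_Z\Tr(G'^2ZG'Z),
\]
against weights of bounded mass which vanish to high order in $N\Im w$. The first expression is bounded using the trace norms and $\|\E\hat Z\otimes\hat Z\|\prec\lambda$. In the second, write the single resolvent as $G(w_*)$ plus a remainder. Use the case $L=0$ of Lemma \ref{lem:norms} for $G(w_*)$, and the Hilbert--Schmidt bound for the remainder. We find $t_*\mathcal L\Theta\prec\lambda N^{C\tau}$. Integrating in $u$, the means of $\Theta$ for $X^\circ$ and for $\Gamma^\circ$ differ by $O(N^{-\tau})$. We may replace $\Gamma^\circ$ by $\Gamma$, because $\Theta$ is $\ell^{-1}$-Lipschitz in $E$.

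It remains to prove concentration. The gradient $B$ of $\Theta$ with respect to $H'$ satisfies $\|B\|+|\Tr B|\le C/\ell$. On $\mathcal C$ its rank is at most $CN\ell\,\Im m'(w_*)\prec N\ell$. The squared gradient in the variables $g_c$ is
\[
t_*\E(\Tr BX^\circ)^2=t_*\E(\Tr B\Gamma^\circ)^2+t_*\E(\Tr BZ)^2\prec t_*/\ell+\lambda N^{C\tau},
\]
with $B$ held fixed. This is $\prec N^{-4\tau}$, and Gaussian concentration completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixedN}]
Fix $\omega$, $\phi$ and $H$ as in Proposition \ref{prop:start}. Apply Lemma \ref{lem:descent} at all $E$ simultaneously, with $t=(1-\theta)\eta_0$. It says that $H+\sqrt tX$ is good at $E+\sqrt t\,\xi_E(X)+i\theta\eta_0$. The shift is continuous in $E$ and is $\prec\eta_0^{1/2}$. By the intermediate value theorem, the new matrix is good at every energy of a slightly smaller interval.

Repeat this with independent copies of $X$. After at most $1/\alpha$ steps we reach a matrix $H_1$ which is good at $E+i\eta$ for all $|E|\le\eta_0^{1/3}/2$, with $N^{\tau-1}\le\eta\le N^{2\tau-1}$.

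We now use the theorem of Landon, Sosoe and Yau \cite[Theorem 2.2]{LSY}, in the following case. Suppose that $\|H_1\|\le N^3$ and $\Im m_1(x+iy)\asymp1$ for $|x-E|\le N^{-1/3}$ and $\eta\le y\le10$. Then the correlation functions of $H_1+\sqrt{t_*}\,\Gamma$ at $E$, rescaled by the density of the free convolution, have the same limits as those of the GOE.

The hypothesis holds for $|E|\le\eta_0^{1/3}/4$. For $y\ge\eta_0^{1/3}$ it follows from Proposition \ref{prop:start} and $\|H_1-H\|\prec\eta_0^{1/2}$. For smaller $y$, write $\Im m_1$ as the Poisson integral of its values at height $\eta$. These values are $1+o(1)$ on the good interval, and the rest of the line contributes $O(y\eta_0^{-1/3})$. In particular $\Im m_1=1+o(1)$ for $\eta\le y\le N^{-1/2}$, so the density of the free convolution is $1/\pi+o(1)$. The process $\Sine$ is determined by its correlation functions. Therefore
\[
\E\,\Theta(H_1+\sqrt{t_*}\,\Gamma,E)=\E e^{-\Sine(f)}+o(1),
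\]
uniformly in $H_1$ and $E$. Apply Lemma \ref{lem:last} at all $E$, and choose $E$ with $E+\sqrt{t_*}\,\xi_E(X)=0$. The perturbations add up to a copy of $Y=\sqrt{t_N}X$, where $t_N=\eta_0-\eta+t_*$. We have shown that w.o.p.
\begin{equation}\label{eq:herm}
\Theta(H+Y,0)=\E e^{-\Sine(f)}+o(1).
\end{equation}

The matrix $U_N(v_0+\mathsf w)$ is conjugate to $e^{i\phi}\frac{1+iH}{1-iH}\,e^{2i\arctan Y}$. So $\phi+2x$ is an eigenphase exactly when
\[
H+\tan(\arctan Y-x)
\]
is singular, with the same multiplicity. This matrix decreases strictly in $x$. For $|x|\le2\ell$ it equals $H+Y-x+o(1/N)$, since $\ell\|Y\|^2\prec\ell\eta_0$. The rescaled eigenphases and the rescaled eigenvalues in this window thus agree up to $o(1)$. Approximating $f$ from above and below, \eqref{eq:herm} gives \eqref{eq:laplace} for the arc $[\phi,\phi+2\ell]$. Admissible values of $\phi$ occur in every interval of length $10/N$. So $I$ can be tiled by such arcs up to a set of measure $o(1)$, and a union bound finishes the proof.
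\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose countably many pairs $(I_k,f_k)$ which determine the convergence in the theorem. Let $d_N(v)$ be the sum of the corresponding left sides of \eqref{eq:laplace} for $U_N(v)$, with weights $2^{-k}$. Changing $v$ by $O(N^{-3})$ in the uniform norm changes $d_N$ by $o(1)$.

Truncating the Fourier series of $\mathsf w$ at $K_1$ changes it by $O(N^{-\infty})$ w.o.p., and $\|\mathsf w\|_{C^r}\le1/K$ w.o.p. Theorem \ref{thm:fixedN} therefore gives an increasing sequence $N_r\to\infty$ with the following property. For $N\ge N_r$ and $10\le R\le r$ there is a random trigonometric polynomial $\mathsf w$ of degree at most $K_1$ such that
\[
\sum_k(1+|k|)^{2r}|\hat{\mathsf w}(k)|^2\le1,\qquad\|\mathsf w\|_{C^6}\le1/r,\qquad\mathbb P\big(d_N(v+\mathsf w)>1/r\big)\le N^{-4},
\]
the last for every $v$ within $N^{-3}$ of $\mathcal V$.

Let $r(k)$ be the largest $r$ with $N_r\le k$, or $0$ if there is none. Let $\gamma$ be the law of
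\[
\sum_{k\ge0}(1+k)^{-r(k)}(g_k\cos2\pi kq+g_k'\sin2\pi kq),
\]
with independent standard Gaussian coefficients. Since $r(k)\to\infty$, this series is almost surely smooth. Let $\gamma'$ be a translate of $\gamma$, fix $R$, and take $r=r(N)$. Then $\mathsf w$ has bounded Cameron--Martin norm.

Let $\mathcal A_N$ be the set of $v$ within $N^{-3}$ of a trigonometric polynomial $v_1$ of degree at most $K_1$ with $\|v_1\|_{C^6}\le R-1$ and $\Lambda+v_1''\ge8+1/R$. Let $\mathcal B_N=\{v\in\mathcal A_N:d_N(v)>1/r\}$. If $v+\mathsf w\in\mathcal B_N$, then $v$ is within $N^{-3}$ of $\mathcal V$. By Fubini's theorem, $\gamma'(\mathcal B_N-\mathsf w)\le N^{-4}$ for some value of $\mathsf w$. The Cameron--Martin formula and Cauchy--Schwarz give $\gamma'(\mathcal B_N)\le CN^{-2}$. So almost every $v$ lies in only finitely many $\mathcal B_N$, for every $R$.

Finally, $\delta_1$ does not depend on $r$. Hence each $v\in\mathcal O$ lies in $\mathcal A_N$ for some fixed $R$ and all large $N$. Thus $d_N(v)\to0$ almost everywhere in $\mathcal O$.
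\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gaps}]
Let $x_j=N(\beta_{j+1}-\beta_j)/2\pi$. For $\phi$ uniform on the circle, $\Xi_\phi$ has no point in $[0,s]$ with probability $N^{-1}\sum(x_j-s)_+$. These convex functions of $s$ converge to the smooth function $E_1$. So their right derivatives converge to $E_1'$.
\end{proof}

\section{Comparison with earlier results}\label{sec:comp}

The trace method of \cite{Ze,GHZ} uses $U^t$ for bounded $t$, and counts eigenphases in fixed arcs. For Anosov systems in the semiclassical limit, the closest result we know is that of Moy \cite{Moy}. For random perturbations depending on the Planck constant $h$, he obtains Gaussian fluctuations with the random matrix variance in energy windows of size at least $Ch/|\log h|$. In the present setting this corresponds to times $O(\log N)$, whereas the spacing distribution involves times of order $N$. Rudnick \cite{Ru} obtained the GOE variance on average over hyperbolic surfaces of large genus. Zirnbauer \cite{Zi} proposed, at a physical level of rigor, to derive universality by averaging over a small family of quantum maps with the same classical limit.

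Universality at the mean spacing is known for many structured random matrices, including band matrices \cite{YY} and random regular graphs \cite{HHW,OAI}. These models involve at least of the order of $N$ random choices. For a fixed smooth $v$, the Fourier modes beyond $N^\epsilon$ move the eigenphases by only $O(N^{-\infty})$. This is why the argument has to work with $N^\delta$ parameters for arbitrarily small $\delta$, and with no arithmetic information about the map.

Several ingredients are borrowed. Small perturbations are used to randomize Anosov propagation in \cite{ER,IV}. Lemma \ref{lem:mix} is a relative of the hyperbolic dispersion estimate of \cite{An} and of the relaxation estimates of \cite{FNW}. The record of visited cells adapts Zhandry's method for quantum queries to a random function \cite{Zh}. The reduction of operator norms to short records is modelled on the treatment of quantum advice in \cite{CGLQ}. Interpolation between a Gaussian series and a reference model appears in \cite{BBH}. Step 2 of Lemma \ref{lem:descent} uses the method of characteristics \cite{SW}, the gain of $\sqrt\eta$ per centered leg found in \cite{CES}, and a hierarchy of loops as in \cite{YY}. The final comparison with a small GOE component follows \cite{XYYY}.

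\section{Appendix: Products of traces with many pairs}

\begin{proposition}\label{prop:gain}
For each $\varrho\in(0,1)$ there are $L_0$ and $c_0>0$ with the following property. Let $Y$ be a centered complex symmetric Gaussian matrix with $\|Y\|\prec1$ and $\|\E Y\otimes Y\|\le N^{-\varrho}$. Let $\mathcal P$ be a set of matrices such that $\Omega(Y;B_0,\dots,B_L)\le N^{-\varrho}$ whenever $L\le L_0$ and $B_i\in\mathcal P$.

Consider a product of $l$ traces $\Tr(B_1Y_{i_1}\cdots B_jY_{i_j})$ in which each of the independent copies $Y_1,\dots,Y_n$ occurs twice. Suppose that all the $B$'s have norm at most $A$, where $A\ge1$, and that all but $l'$ of them belong to $\mathcal P$. Then, for fixed $n$, the expectation of the product is $\prec A^{2n}N^{l+l'-c_0n}$.
\end{proposition}

\begin{proof}
Let $k$ be an integer with $\varrho\sqrt k\ge200$, and put $L_0=k^2$. Cut each trace into strings of $k^2$ consecutive legs and at most one shorter string. There are at most $2n/k^2+l$ strings.

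\smallskip\noindent\textbf{Case 1.} Suppose that at least $n/2k^2$ strings contain both legs of some pair. Discard the at most $l'$ of them that contain a matrix outside $\mathcal P$, and choose an innermost pair in each of the others. The legs between the two members of a chosen pair are distinct copies of $Y$, and none of them is chosen. Average over the chosen pairs first. Each gives a matrix of the kind that defines $\Omega$. All moments of its norm are comparable, since it is a Gaussian polynomial of bounded degree. H\"older's inequality gives the bound $A^{2n}N^lN^{-\varrho(n/2k^2-l')}$.

\smallskip\noindent\textbf{Case 2.} Otherwise at least $3n/4$ pairs join two different strings. Cut each string into at most $k$ blocks of at most $k$ legs. Independently for each string, choose a direction and a shift $s\in\{1,\dots,4k\}$ uniformly at random. Give the $j$th block in that direction the time $j+s$.

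Consider two blocks in different strings which are joined by $a\ge1$ pairs. By the Erd\H os--Szekeres theorem, at least $\sqrt a\ge a/\sqrt k$ of these pairs occur in the same order in both blocks, or in opposite orders. Select these pairs if the following three events occur:
\begin{itemize}
\item the chosen directions make their orders agree;
\item the two blocks have the same time;
\item no other block joined to either of them has that time.
\end{itemize}
The successive conditional probabilities are at least $1/2$, $1/8k$ and $1/2$. For the last one, there are at most $2k$ such blocks, and each has that time with probability at most $1/4k$. Some choice of directions and shifts therefore selects at least $n/50k^{3/2}$ pairs. Fix this choice.

Sum over the matrix indices at the cuts between strings. The product of traces becomes a sum of at most $N^{2n/k^2+l}$ matrix entries of the tensor product of the strings, the reversed strings being transposed. Order the factors of this tensor product by time. Each block is matched with at most one other, and the selected pairs between matched blocks occur in the same order. So we can make the two legs of every selected pair adjacent. Averaging over a selected pair then gives a factor $\E Y\otimes Y$. The expectation is thus
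\[
\prec A^{2n}N^{2n/k^2+l}N^{-\varrho n/50k^{3/2}}\le A^{2n}N^{l-2n/k^2}.
\]
In both cases we may take $c_0=\varrho/2k^2$.
\end{proof}

\end{document}
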